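\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\DeclareMathOperator*{\vol}{vol}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Prob}{{\mathbf P}}
\newcommand{\Ex}{{\mathbf E}}
\newcommand{\e}{{\epsilon}}
\newcommand{\GmodH}{{\Gamma\backslash\HH}}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
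\newcommand{\modsym}[2]{\left\langle #1,#2 \right\rangle}

\begin{document}
\title{Modular symbols are normal uniformly in the level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the modular symbols of denominator at most $T$ attached to any
elliptic curve over $\Q$, or any weight two newform without complex
multiplication, of level $N$ obey the Gaussian law with error
$O(\sqrt{\log N/\log T})$, the constant being absolute. We also find their size
in the range $T=N^2$ of Goldfeld's conjecture. The proof controls the spectral
deformation of the Eisenstein series by means of the arithmetic Hodge index
theorem.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma=\Gamma_0(N)$ and let $f$ be a cusp form of weight $2$ for $\Gamma$.
Its modular symbols are the periods
\[
\modsym{\gamma}{f}=-2\pi i\int_{z_0}^{\gamma z_0}f(z)\,dz,\qquad \gamma\in\Gamma .
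\]
They depend only on the double coset of $\gamma$ in
$\Gamma_\infty\backslash\Gamma/\Gamma_\infty$. Write $S(T)$ for the set of double
cosets whose lower left entry satisfies $0<c\le T$, and $\Prob_T$, $\Ex_T$ for
probability and expectation under the uniform measure on $S(T)$. We put
$V=\vol(\GmodH)$ and
\[
\widetilde{\modsym{\gamma}{f}}=\sqrt{\frac{V}{8\pi^2\norm{f}^2}}\,\modsym{\gamma}{f},
\qquad \norm{f}^2=\int_{\GmodH}y^2\abs{f}^2d\mu .
\]
Petridis and Risager \cite{PR1,PR2} showed that for fixed $f$ the values
$\widetilde{\modsym{\gamma}{f}}/\sqrt{2\log T}$ become Gaussian as $T\to\infty$.
The arithmetic questions behind their work concern the dependence on $f$. In
this paper we let $f$ and $N$ vary.

\begin{introtheorem}\label{thmA}
Let $f$ be a newform of weight $2$ for $\Gamma_0(N)$ without complex
multiplication. For $T\ge N^2$ and every interval $I\subset\R$,
\[
\Prob_T\left(\frac{\Re\widetilde{\modsym{\gamma}{f}}}{\sqrt{2\log T}}\in I\right)
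=\frac1{\sqrt{2\pi}}\int_I e^{-x^2/2}dx+O\left(\sqrt{\frac{\log N}{\log T}}\right).
\]
The implied constant is absolute.
\end{introtheorem}

Thus the Gaussian law holds with accuracy $O(A^{-1/2})$ at $T=N^A$. The level is
arbitrary and there is no exceptional set of forms. If $f$ has complex
multiplication, all our results hold with constants depending on the CM field.
Only nine such fields occur for elliptic curves over $\Q$, so for these curves
the constants are always absolute.

Different newforms give independent symbols.

\begin{introtheorem}\label{thmB}
Let $f_1,\dots,f_k$ be distinct newforms as in Theorem \ref{thmA} and let
$(x_1,\dots,x_k)\in\C^k$ be a unit vector. For $T\ge N^2$ and every interval $I$,
\[
\Prob_T\left(\frac{\Re\sum_i x_i\widetilde{\modsym{\gamma}{f_i}}}{\sqrt{2\log T}}\in I\right)
=\frac1{\sqrt{2\pi}}\int_I e^{-x^2/2}dx+O\left(k\sqrt{\frac{\log N}{\log T}}\right).
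\]
In particular, if $k$ is fixed and $\log T/\log N\to\infty$, the $2k$ real and
imaginary parts of the $\widetilde{\modsym{\gamma}{f_i}}/\sqrt{2\log T}$ converge
in law to independent standard Gaussians.
\end{introtheorem}

Suppose now that $f$ has rational coefficients. Its symbols span a lattice
$\Z\Omega_1+\Z\Omega_2$, of covolume $\mathcal A$ say, and we write
\[
\modsym{\gamma}{f}=n_1(\gamma)\Omega_1+n_2(\gamma)\Omega_2 .
\]
Goldfeld \cite{G1,G2} conjectured that, in a suitable basis, $n_i(\gamma)\ll N^{k}$ for
$\abs{c}\le N^2$ and some fixed $k$, and he related this to Szpiro's conjecture.
This was the original reason for studying the distribution of modular symbols
\cite{PR1}. We find the size of the $n_i$ in exactly this range. Let $\deg f$ be
the degree of the map $X_0(N)\to\C/(\Z\Omega_1+\Z\Omega_2)$ and put
\[
R_1=\abs{\Omega_2}\sqrt{\frac{\deg f\cdot\log N}{\mathcal AV}},\qquad
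R_2=\abs{\Omega_1}\sqrt{\frac{\deg f\cdot\log N}{\mathcal AV}} .
\]

\begin{introtheorem}\label{thmC}
There is an absolute constant $\delta>0$ such that, for all large $N$, every
rational newform of level $N$, $i=1,2$ and $B\ge1$,
\[
\Prob_{N^2}\bigl(\abs{n_i}\ge \tfrac12R_i\bigr)\ge\delta,\qquad
\Prob_{N^2}\bigl(\abs{n_i}\ge BR_i\bigr)\ll\frac1{B^2}+\sqrt{\frac{\log\log N}{\log N}} .
\]
\end{introtheorem}

We have $\abs{\Omega_1\Omega_2}\ge\mathcal A$ and $V\ll N\log\log N$. So if
$\abs{n_1},\abs{n_2}\le N^k$ holds merely outside a proportion less than $\delta$
of $S(N^2)$, then $\deg f\ll N^{2k+1}$. We do not prove Goldfeld's conjecture,
nor do we obtain a limit law at $T=N^2$.

Other refinements of \cite{PR1} include the dynamical approach of Lee and Sun
\cite{LS} and the recent proof \cite{FD} of the conjecture of Mazur and Rubin
\cite{MR} for a single denominator. There, too, $f$ is fixed. The difficulty in
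varying $f$ is that its mass might sit on a small part of the surface, which
most geodesics of length $2\log T$ never meet. We measure this by
\[
\kappa(f)=\frac{V}{\norm f^4}\int_{\GmodH}y^4\abs{f}^4d\mu\ \ge1 ,
\]
and our spectral argument needs $\log T$ to be large compared with $\kappa(f)$.
The analytic bounds for individual newforms in \cite{BK,KNS} save only a power
of $N$ on the trivial estimate. Inserted here, bounds of that quality would
require $T>\exp(N^{c})$. In Section \ref{sec:heights} we obtain
$\kappa(f)\ll\log N$ from arithmetic intersection theory. The reading of an
intersection number as the mutual energy of two measures is familiar from
arithmetic dynamics \cite{Z,PST}.

The remaining sections follow the plan of Phillips--Sarnak \cite{PS} and
Petridis--Risager \cite{PR1}: we deform the trivial character and follow the
leading pole of the Eisenstein series. The sup norm of the perturbation is not
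small in our range. We therefore use variational estimates, which involve only
$\kappa(f)$, in place of power series in the deformation parameter.

Throughout, $dm=d\mu/V$, $\nu=V/N$, $e(z)=e^{2\pi iz}$ and
$f=\sum a(n)e(nz)$. We have $N\ge11$ and $1\le\nu\ll\log\log N$. Lengths of
$1$-forms refer to the hyperbolic metric.

\section{Bounding the fourth moment using heights}\label{sec:heights}

Put $w=Vy^2\abs f^2/\norm f^2$, so that $\int w\,dm=1$ and
$\int w^2dm=\kappa(f)$. We also need
\[
\varpi(f)=\frac V{\norm f^2}\sum_{n\ge1}\frac{\abs{a(n)}^2}{n^2}e^{-4\pi n/N}.
\]

\begin{theorem}\label{fourth}
For a newform $f$ as in Theorem \ref{thmA} we have
$\kappa(f)+\varpi(f)\ll\log N$.
\end{theorem}

We use Zhang's intersection pairing \cite{Z} for integrable adelic line bundles
on the curve $X=X_0(N)$ over $\Q$, and the following facts about it.
\begin{enumerate}
\item If $\overline L$ is nef then $\overline L{}^2\ge0$. A symmetric ample
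bundle on an abelian variety is nef with its canonical metrics, and pullbacks
of nef bundles are nef \cite{Z,YZ}.
\item If $\deg D=0$ then $\overline D{}^2\le0$. This is the Hodge index theorem
of Faltings and Hriljac, in the adelic form of \cite{YZ}.
\item If $\overline L,\overline M$ are nef and $\mathbf s$ is a nonzero section
of $M$, then \cite{CLT}
\[
\overline L\cdot\overline M=h_{\overline L}(\operatorname{div}\mathbf s)
-\sum_v\int\log\norm{\mathbf s}_v\,c_1(\overline L)_v .
\]
At a prime $p$, $c_1(\overline L)_p$ is a measure on the Berkovich curve over
$\C_p$. It vanishes on any open set on which $L$ has a nowhere vanishing
analytic section of constant norm \cite{CL}.
\end{enumerate}

Let $J$ be the Jacobian of $X$ and let $\iota:X\to J$ send the cusp $\infty$ to
$0$. Fix a symmetric ample bundle $\overline\Theta$ on $J$ with its canonical
metrics. Let $\mathbb T\subset\operatorname{End}_\Q J$ be the ring generated by
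the $T_p$ with $p\nmid N$. For $0\ne\tau\in\mathbb T$ put
\[
\overline L=(\tau\iota)^*\overline\Theta .
\]
The cusps are torsion in $J$ by the Manin--Drinfeld theorem \cite{D}, so they
have height zero with respect to $\overline L$.

\begin{lemma}\label{discs}
For every prime $p$ the measure $c_1(\overline L)_p$ vanishes on the set where
the modular invariant satisfies $\abs{j}_p>1$.
\end{lemma}

\begin{proof}
By Tate's uniformization this set is a disjoint union of open unit discs
centred at the cusps, with roots of the Tate parameter as coordinates
\cite[Chapters 8 and 10]{KM}. Let $\mathbb D$ be one of them. Multiplying $\tau$
by an integer multiplies the measure by a positive constant, so we may assume
that $h=\tau\iota:\mathbb D\to J$ has $h(0)=0$.

Choose a small closed polydisc $W\subset\operatorname{Lie}J$ on which $\exp$ is
an isomorphism onto a subgroup of $J$, and such that $\Theta$ has a section of
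norm $1$ on $\exp W$ for some model metric. In terms of this section the
isomorphism $[2]^*\Theta\simeq\Theta^{4}$ is given by a unit on $W$, which has
constant absolute value. The section therefore has constant norm at each step
of Tate's limit, and so for the canonical metric.

The invariant differentials pull back to analytic forms on $\mathbb D$.
Integrating them termwise gives an analytic map
$\ell:\mathbb D\to\operatorname{Lie}J$ with $\ell(0)=0$. If $\mathbb D'$ is a
closed subdisc about $0$, then $p^r\ell(\mathbb D')\subset W$ for large $r$. The
maps $\exp(p^r\ell)$ and $[p^r]h$ agree near $0$, hence on $\mathbb D'$. So
$([p^r]h)^*\overline\Theta$ has a nowhere vanishing section of constant norm on
$\mathbb D'$. This bundle is the $p^{2r}$-th power of $\overline L$, and the
interiors of the discs $\mathbb D'$ exhaust $\mathbb D$.
\end{proof}

\begin{proposition}\label{hodge}
For every newform $f$ we have $\kappa(f)\ll1+H(f)$, where
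\[
H(f)=\int_{\GmodH}\log(1+\abs j^2)\,w\,dm .
\]
\end{proposition}

\begin{proof}
Give $\mathcal O(1)$ on $\PP^1$ the standard metrics at the primes and the
Fubini--Study metric at infinity, and put $\overline M=j^*\overline{\mathcal O}(1)$.
This bundle is nef of degree $n_0=3V/\pi$, and
\[
\frac{c_1(\overline M)_\infty}{n_0}=\rho\,dm,\qquad
\rho=\frac{y^2\abs{j'}^2}{3(1+\abs j^2)^2}.
\]
The function $\rho$ is bounded and does not depend on $N$. Let $\mathbf s$ be
the section whose divisor is $j^*(\infty)$. Then
$-\log\norm{\mathbf s}_p=\log^+\abs j_p$ and
$-\log\norm{\mathbf s}_\infty=\frac12\log(1+\abs j^2)$. By (iii), the remark on
cusps and Lemma \ref{discs},
\[
\overline L\cdot\overline M=\frac12\int\log(1+\abs j^2)\,c_1(\overline L)_\infty .
\]
Let $d=\deg L$ and, in additive notation,
$\overline D=n_0\overline L-d\,\overline M$. This has degree zero, and by (i)
\begin{equation}\label{Dsquare}
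-\overline D{}^2\le2n_0d\;\overline L\cdot\overline M .
\end{equation}

Let $\psi$ be a smooth real function on $X(\C)$, invariant under complex
conjugation. Let $\overline{\mathcal O}(\psi)$ be the trivial bundle with
$\norm1_\infty=e^{-\psi}$. By (ii), for every real $t$,
\[
0\ge\bigl(\overline D+\overline{\mathcal O}(t\psi)\bigr)^2
=\overline D{}^2+2t\int\psi\,c_1(\overline D)_\infty
-\frac{t^2}{2\pi}\int\abs{d\psi}^2d\mu .
\]
Take the discriminant, use \eqref{Dsquare} and divide by $(n_0d)^2$. With
$\mu_\tau=c_1(\overline L)_\infty/d$ this gives
\begin{equation}\label{energy}
\left(\int\psi\,(d\mu_\tau-\rho\,dm)\right)^2
\le\frac16\int\log(1+\abs j^2)\,d\mu_\tau\cdot\int\abs{d\psi}^2dm .
\end{equation}

By multiplicity one, $\mathbb T\otimes\R$ contains the projection of
$S_2(\Gamma)$ onto $\C f$. Choose $\tau_r\in\mathbb T$ and positive integers
$b_r$ such that $\tau_r/b_r$ tends to this projection. The curvature of
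$\overline\Theta$ is a positive translation invariant form. Hence
$\mu_{\tau_r}$ converges, as a smooth form on $X(\C)$, to the probability
measure proportional to $\abs f^2dx\,dy$, which is $w\,dm$. So \eqref{energy}
holds with $w\,dm$ in place of $d\mu_\tau$.

The function $w$ is invariant under $z\mapsto-\bar z$. It is continuous on
$X(\C)$, smooth outside a finite set, and has finite Dirichlet integral. By
approximation we may therefore take $\psi=w$. With
$\Delta=y^2(\partial_x^2+\partial_y^2)$ we have $\Delta\log w=-2$ away from the
zeros of $f$, so that $w\Delta w=\abs{dw}^2-2w^2$ everywhere. Integrating gives
$\int\abs{dw}^2dm=\kappa(f)$. Consequently
\[
\kappa(f)\le\sup\rho+\sqrt{H(f)\kappa(f)/6}. \qedhere
\]
\end{proof}

It remains to estimate $H(f)$ and $\varpi(f)$. Put $s_1=1+1/\log N$ and
\[
R(s)=\sum_{(n,N)=1}\frac{a(n)^2}{n^{s+1}}
=\frac{\zeta^{(N)}(s)L^{(N)}(s,\Ad f)}{\zeta^{(N)}(2s)},
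\]
where the superscript removes the Euler factors at the primes dividing $N$.

\begin{lemma}\label{RS}
We have $R(s_1)\ll\log N\cdot\Res_{s=1}R(s)$.
\end{lemma}

\begin{proof}
The function $L(s,\Ad f)$ has no zero in a disc $\abs{s-1}\le c/\log N$. For $f$
without complex multiplication this is the theorem of Goldfeld, Hoffstein and
Lieman \cite{HL}, with $c$ absolute; see \cite[Theorem 5.44]{IK}. In the CM case
$L(s,\Ad f)$ is the product of the quadratic $L$-function of the CM field and a
Hecke $L$-function of infinite order. The classical zero-free region then
applies, with $c$ depending on the field.

For real $s\in[1,s_1]$ we have \cite[Proposition 5.7]{IK}
\[
\frac{L'}{L}(s,\Ad f)=\sum_{\abs{\varrho-1}<1}\Re\frac1{s-\varrho}+O(\log N),
\]
the sum being over zeros. Each term is nonnegative and at most a constant times
its value at $s_1$. At $s_1$ the left side is $O(\log N)$ by Deligne's bound. So
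$L'/L\ll\log N$ on $[1,s_1]$. The Euler factors at $p\mid N$ have total
logarithmic derivative $O(\log N)$, and $\zeta(s_1)\ll\log N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fourth}]
The series $\sum_n a(n)^2n^{-s-1}$ has residue $16\pi^2\norm f^2/V$ at $s=1$. It
is the product of $R(s)$ and a decreasing function of $s\ge1$. Since
$n^{s_1-1}e^{-4\pi n/N}\ll1$, Lemma \ref{RS} gives $\varpi(f)\ll\log N$.

Let $E_1(z,s)$ be the Eisenstein series for $\mathrm{SL}_2(\Z)$. On the standard
fundamental domain, and hence everywhere, $\log(1+\abs j^2)\ll E_1(z,s_1)$. We
index the cosets $\Gamma\sigma$ in $\mathrm{SL}_2(\Z)$ by their bottom rows
$x=(c:d)\in\PP^1(\Z/N\Z)$ and write
\[
f|\sigma=\sum_{0<r\in N^{-1}\Z}a_x(r)e(rz),\qquad B(r)=\sum_x\abs{a_x(r)}^2 .
\]
Unfolding gives
\begin{equation}\label{unfold}
\int E_1(z,s)\,w\,dm=\frac{\Gamma(s+1)}{(4\pi)^{s+1}\norm f^2}\sum_r\frac{B(r)}{r^{s+1}} .
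\end{equation}

For $p\nmid N$ write $xp=(c:pd)$; this permutes $\PP^1(\Z/N\Z)$. Apply
$|\sigma$ to $T_pf=a(p)f$ and reduce the resulting matrices to the
representatives
$\left(\begin{smallmatrix}1&Nb\\0&p\end{smallmatrix}\right)$, $b\bmod p$, and
$\left(\begin{smallmatrix}p&0\\0&1\end{smallmatrix}\right)$. We obtain
\[
a(p)a_x(r)=a_{xp^{-1}}(pr)+p\,a_{xp}(r/p).
\]
By induction $a_{xp^{-l}}(p^lr)=a(p^l)a_x(r)$ when $p\nmid Nr$. The last sum in
\eqref{unfold} is therefore $Z(s)R(s)$, where $Z(s)=\sum B(r)r^{-s-1}$ runs over
those $r$ composed only of primes dividing $N$. Comparing residues at $s=1$,
\[
Z(1)\Res_{s=1}R(s)=48\pi\norm f^2 .
\]
As $r\ge1/N$, we have $Z(s_1)\le N^{s_1-1}Z(1)\ll Z(1)$. Lemma \ref{RS} now gives
$H(f)\ll\log N$, and Proposition \ref{hodge} completes the proof.
\end{proof}

\section{Finding the smallest eigenvalue using perturbation theory}

From now on $f$ is any nonzero form in $S_2(\Gamma)$, scaled so that
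$4\pi^2\norm f^2=V$. We put
\[
\alpha=\Re(-2\pi if(z)\,dz),\qquad A(z)=\int_{i\infty}^z\alpha,\qquad
K=\kappa(f)+\varpi(f)+\log N .
\]
Then $\abs\alpha^2=w$. For real $\e$ let
$\chi_\e(\gamma)=\exp(i\e\Re\modsym\gamma f)$. This character is trivial on all
parabolic and elliptic elements. Multiplication by $e^{i\e A}$ identifies the
operator $-\Delta$ on $L^2(\GmodH,\chi_\e)$ with the operator $L_\e$ defined by
the form
\[
Q_\e(u)=\int\abs{du+i\e u\alpha}^2dm,\qquad u\in H^1(\GmodH).
\]
In this section $\norm\cdot_2$ is the norm of $L^2(dm)$. Selberg's bound
$\lambda_1\ge3/16$ \cite{S} says that
\begin{equation}\label{poincare}
\norm{g-\textstyle\int g\,dm}_2^2\le\tfrac{16}3\norm{dg}_2^2 .
\end{equation}

\begin{lemma}\label{gap}
For every $\e$, the spectrum of $L_\e$ below $1/48$ consists of at most one
simple eigenvalue.
\end{lemma}

\begin{proof}
Let $u_1,u_2\in H^1$ be orthonormal, and suppose that $Q_\e(u)\le\eta$ for all
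$u=z_1u_1+z_2u_2$ with $(z_1,z_2)$ on the unit sphere of $\C^2$. Since
$\abs{d\abs u}\le\abs{du+i\e u\alpha}$, \eqref{poincare} gives
$(\int\abs u\,dm)^2\ge1-16\eta/3$. The mean of $\abs{z_1}$ on the sphere is
$2/3$, so the mean of $\int\abs u\,dm$ is
\[
\frac23\int\sqrt{\abs{u_1}^2+\abs{u_2}^2}\,dm\le\sqrt{8/9}.
\]
Hence $\eta\ge1/48$. The claim follows from the min-max principle.
\end{proof}

\begin{proposition}\label{eigen}
There is an absolute $c_0\in(0,1/400]$ such that, if $\e^2K\le c_0$, the bottom
of the spectrum of $L_\e$ is an eigenvalue $\lambda$ with
\[
\e^2/2\le\lambda\le\e^2,\qquad \lambda=\e^2\bigl(1+O(\abs\e\sqrt K)\bigr).
\]
It has an eigenfunction $u$ with $\norm u_2=1$ and $\norm{u-1}_2\ll\abs\e$.
\end{proposition}

\begin{proof}
Since $Q_\e(1)=\e^2<1/48$, Lemma \ref{gap} provides the eigenvalue
$\lambda\le\e^2$. Write $\lambda=s_0(1-s_0)$ with $s_0>1/2$, so that
$1-s_0\le2\lambda\le1/200$. Choose $u$ with $\norm u_2=1$ and $b=\int u\,dm\ge0$.

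By its Fourier expansion, $u$ and $\abs{du}$ are $O(y^{1-s_0})$ in every cusp.
So $\abs u^2u\in H^1$. Testing the eigenvalue equation against this function and
taking real parts, we find
\[
\lambda\int\abs u^4dm=\int\abs u^2\abs{du+i\e u\alpha}^2dm
+\tfrac12\norm{d\abs u^2}_2^2 .
\]
With \eqref{poincare} this gives
$\int\abs u^4dm-1\le\frac{32}3\lambda\int\abs u^4dm$. Therefore
$\norm{\abs u^2-1}_2\ll\abs\e$, and
\[
\int w\abs u^2dm\le1+\norm w_2\norm{\abs u^2-1}_2\ll1 .
\]
It follows that $\norm{du}_2\le\sqrt\lambda+\abs\e\norm{u\alpha}_2\ll\abs\e$.
Writing $u=b+v$ and using \eqref{poincare} again, we get $\norm v_2\ll\abs\e$ and
$b=1+O(\e^2)$.

The form $\alpha$ is square integrable and co-closed, so it is orthogonal to
$dv$. Hence
\begin{align*}
\lambda&=\norm{dv+i\e v\alpha}_2^2+\e^2\int w\bigl(\abs u^2-\abs v^2\bigr)dm\\
&\ge\e^2\left(b^2+2b\,\Re\int wv\,dm\right)
\ge\e^2\bigl(1-O(\abs\e\sqrt{\kappa(f)})\bigr).
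\end{align*}
The bound $\lambda\ge\e^2/2$ follows on taking $c_0$ small.
\end{proof}

\section{Growth on vertical lines}

Assume from now on that $\e^2K\le c_0$. The Eisenstein series
\[
E(z,s)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}
\overline{\chi_\e}(\gamma)\,\Im(\gamma z)^s
\]
has constant term $y^s+\phi(s)y^{1-s}$ at $\infty$, where for $\Re s>1$
\begin{equation}\label{scatter}
\phi(s)=\sqrt\pi\,\frac{\Gamma(s-1/2)}{\Gamma(s)}D(s),\qquad
D(s)=\sum_{\gamma\in S(\infty)}\frac{\chi_\e(\gamma)}{c^{2s}} .
\end{equation}
Here we have used that inversion preserves $\abs c$ and conjugates $\chi_\e$.

All nonzero $c$ have $\abs c\ge N$, so the region $\Gamma_\infty\backslash\{y>1/N\}$
embeds in $\GmodH$. Let $\mathcal B$ be its part with $y<2/N$. Then
$\mu(\mathcal B)=N/2$. We put
\[
\beta=\frac1{\mu(\mathcal B)}\int_{\mathcal B}e^{i\e A}d\mu .
\]
Since $A=-\Re\sum a(n)e(nz)/n$, Parseval's identity shows that the mean of $A^2$
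on $\mathcal B$ is $O(\varpi(f))$. Using $\cos t\ge1-t^2/2$ we get
\begin{equation}\label{beta}
1-O(\e^2K)\le\abs\beta^2\le1 .
\end{equation}

\begin{proposition}\label{vertical}
Put $\sigma_0=99/100$. In $\sigma=\Re s\ge\sigma_0$ the function $\phi(s)$ is
holomorphic except for at most a simple pole at $s_0$, and
\[
\Res_{s=s_0}\phi(s)=\frac{N^{2-2s_0}}V\bigl(\abs\beta^2+O(\abs\e\sqrt\nu)\bigr).
\]
Moreover $\phi(s)\ll N^{1-2\sigma}$ if $\sigma=\sigma_0$, and also if
$\sigma_0\le\sigma\le2$ and $\abs{\Im s}\ge1$.
\end{proposition}

\begin{proof}
We use the construction of \cite{CdV}, with the cutoff placed at height $1/N$.
Fix a smooth function $\eta$ that vanishes on $(0,1]$ and equals $1$ on
$[2,\infty)$. Let $h_s$ be the $\chi_\e$-automorphic function equal to
$\eta(Ny)y^s$ on the embedded region and to zero elsewhere. Then
$F_s=(-\Delta-s(1-s))h_s$ is supported on $\mathcal B$, where it is
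$O(\abs sN^{-\sigma})$. So its norm in $L^2(d\mu)$ is $O(\abs sN^{1/2-\sigma})$.
The formula
\begin{equation}\label{resolvent}
E(\cdot,s)=h_s-(-\Delta-s(1-s))^{-1}F_s
\end{equation}
holds for $\sigma>1$ and continues $E$ to $\sigma>1/2$. By Lemma \ref{gap} the only
possible pole with $\sigma\ge\sigma_0$ is $s_0$.

For $y\ge2/N$ the constant term of $E-h_s$ is $\phi(s)y^{1-s}$. Comparing norms
in \eqref{resolvent},
\[
\abs{\phi(s)}N^{\sigma-1/2}\ll
\frac{\abs sN^{1/2-\sigma}}{\dist(s(1-s),\operatorname{Spec}L_\e)} .
\]
The spectrum lies in $[0,1/400]\cup[1/48,\infty)$, while
$\sigma_0(1-\sigma_0)=0.0099$ and $\abs{\Im s(1-s)}=(2\sigma-1)\abs{\Im s}$. So
the distance is $\gg\abs s$ in both stated regions.

The eigenfunction $u_0=V^{-1/2}e^{i\e A}u$ has norm one in $L^2(d\mu)$. Let
$a_0y^{1-s_0}$ be its constant term at $\infty$. Integration by parts gives
$\int F_{s_0}\overline{u_0}\,d\mu=-(2s_0-1)\overline{a_0}$. Hence, by
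\eqref{resolvent}, $E$ has residue $\overline{a_0}u_0$ and $\phi$ has residue
$\abs{a_0}^2$. Finally we average $\sqrt V u_0$ over $\mathcal B$. Since
$m(\mathcal B)=1/(2\nu)$, Proposition \ref{eigen} and Cauchy--Schwarz give
\[
\sqrt V\,a_0N^{s_0-1}\bigl(1+O(\e^2)\bigr)=\beta+O(\abs\e\sqrt\nu).\qedhere
\]
\end{proof}

\section{Estimating character sums involving modular symbols}

\begin{proposition}\label{charfn}
If $T\ge N^2$ and $\e^2K\le c_0$, then
\[
\Ex_T\,\chi_\e(\gamma)=\left(\frac TN\right)^{-2(1-s_0)}
\bigl(\abs\beta^2+O(\abs\e\sqrt\nu)\bigr)+O(T^{-1/300}).
\]
\end{proposition}

\begin{proof}
Put $Y=T/N$ and $U=Y^{1/100}$. Let $\Psi$ be a smooth decreasing function, equal
to $1$ on $[0,1]$ and to $0$ on $[1+1/U,\infty)$, with $\Psi^{(l)}\ll_l U^l$. For
$1\le\Re s\le4$ its Mellin transform satisfies
\[
\widetilde\Psi(s)=\frac1s+O\left(\frac1U\right),\qquad
\widetilde\Psi(s)\ll\frac1{\abs s}\min\left(1,\frac{U^2}{\abs s^2}\right).
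\]
We have
\[
\sum_{\gamma\in S(\infty)}\chi_\e(\gamma)\Psi(c/T)
=\frac1{2\pi i}\int_{\Re s=2}2\widetilde\Psi(2s)D(s)T^{2s}ds .
\]
Move the contour to $\Re s=\sigma_0$. By \eqref{scatter}, Stirling's formula and
Proposition \ref{vertical}, $D(s)\ll\abs s^{1/2}N^{1-2\sigma}$ on the new line and
on the horizontal segments. The new integral is thus
$O(NY^{2\sigma_0}U^{1/2})$. The residue at $s_0=1+O(\e^2)$ is
\[
\frac{T^2}{\pi V}\,Y^{-2(1-s_0)}\bigl(\abs\beta^2+O(\abs\e\sqrt\nu+1/U)\bigr).
\]
There are at most $c$ double cosets with a given $c$, and $N\mid c$. Removing
$\Psi$ therefore costs $O(T(Y/U+1))$. After division by $T^2/(\pi V)$, the errors
that do not involve $\e$ total $O(\nu Y^{-1/100})$. This is $O(T^{-1/300})$, since
$Y\ge\sqrt T$ and $\nu\ll\log\log T$. The case $\e=0$ gives
$\#S(T)=T^2(\pi V)^{-1}(1+O(T^{-1/300}))$, and the result follows on dividing.
\end{proof}

\section{The distribution of modular symbols}

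\begin{theorem}\label{general}
For every nonzero $f\in S_2(\Gamma_0(N))$, every $T\ge N^2$ and every interval $I$,
\[
\Prob_T\left(\frac{\Re\widetilde{\modsym{\gamma}{f}}}{\sqrt{2\log T}}\in I\right)
=\frac1{\sqrt{2\pi}}\int_Ie^{-x^2/2}dx+O\left(\sqrt{\frac K{\log T}}\right).
\]
\end{theorem}

\begin{proof}
With our scaling of $f$ the random variable is
$Z=\Re\modsym\gamma f/(2\sqrt{\log T})$. Put $\theta=\sqrt{K/\log T}$, which we may
assume to be small. Let $\e=\xi/(2\sqrt{\log T})$ with $\abs\xi\le c_1/\theta$,
where $c_1$ is a small absolute constant. Since $1-s_0=\lambda+O(\lambda^2)$ and
$\log N\le K$, Proposition \ref{eigen} gives
\[
2(1-s_0)\log(T/N)=\frac{\xi^2}2\bigl(1+O(\abs\xi\theta+\theta^2)\bigr)\ge\frac{\xi^2}4 .
\]
Proposition \ref{charfn} and \eqref{beta} then yield
\begin{equation}\label{closeness}
\Ex_Te^{i\xi Z}-e^{-\xi^2/2}\ll\theta\bigl(\abs\xi+\abs\xi^3\bigr)e^{-\xi^2/4}+T^{-1/300}.
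\end{equation}

Suppose first that $I\subset[-\log T,\log T]$. The Beurling--Selberg majorant and
minorant of its indicator function \cite{V} can be chosen with Fourier
transforms supported in $\abs\xi\le c_1/\theta$ and with $L^1$ error $O(\theta)$.
These transforms are $O(\min(\log T,1/\abs\xi)+\theta)$. Integrating them against
\eqref{closeness} proves the claim with error
\[
O\bigl(\theta+T^{-1/300}(\log T)^{3/2}\bigr)=O(\theta).
\]
Taking $I=[-\log T,\log T]$ shows that $\Prob_T(\abs Z>\log T)\ll\theta$, which
settles all other intervals.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
Let $f=\sum_ix_if_i/\norm{f_i}$. The $f_i$ are orthogonal, so $\norm f=1$ and
$\widetilde{\modsym\gamma f}=\sum_ix_i\widetilde{\modsym\gamma{f_i}}$. By
Minkowski's inequality and Theorem \ref{fourth}, we have $\kappa(f)\ll k^2\log N$
and $\varpi(f)\ll k\log N$. Now apply Theorem \ref{general}. The last assertion of
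Theorem \ref{thmB} follows by the Cram\'er--Wold device, and Theorem \ref{thmA} is
the case $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $f$ be the rational newform, with $a(1)=1$. Comparing areas gives
$4\pi^2\norm f^2=\mathcal A\deg f$. Also
$n_1=\pm\Im\bigl(\overline{\Omega_2}\modsym\gamma f\bigr)/\mathcal A$, and similarly
for $n_2$. Hence
\[
Z=\frac{n_i}{R_i}=\frac{\Re\modsym\gamma g}{\sqrt{\log N}}
\]
for a scalar multiple $g$ of $f$ with $4\pi^2\norm g^2=V$. For this $g$ we have
$K\ll\log N$ by Theorem \ref{fourth}. So there is an absolute $\xi_0\in(0,1]$ such
that Proposition \ref{charfn} applies with $T=N^2$ and $\e=\xi/\sqrt{\log N}$
whenever $\abs\xi\le\xi_0$. Proposition \ref{eigen} gives
$\xi^2\le2(1-s_0)\log N\le4\xi^2$. Together with \eqref{beta} we obtain
\[
1-O(\xi^2+\eta_N)\le\Ex_{N^2}\cos(\xi Z)\le1-\xi^2/2+O(\eta_N),\qquad
\eta_N=\sqrt{\frac{\log\log N}{\log N}} .
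\]
For $B\ge2/\xi_0$ the left inequality gives
\[
\Prob_{N^2}(\abs Z\ge B)\le\frac B2\int_{-2/B}^{2/B}\Ex_{N^2}(1-\cos\xi Z)\,d\xi
\ll B^{-2}+\eta_N ,
\]
and for smaller $B$ this bound is trivial. The right inequality at $\xi_0$ gives
\[
\frac{\xi_0^2}2-O(\eta_N)\le\Ex_{N^2}(1-\cos\xi_0Z)
\le\frac{\xi_0^2}8+2\,\Prob_{N^2}\bigl(\abs Z\ge\tfrac12\bigr).
\]
We may thus take $\delta=\xi_0^2/8$ for all large $N$.
\end{proof}

\end{document}
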